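\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{algorithm,algorithmic}
\usepackage[authoryear,round]{natbib}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dom}{dom}

\title{Exact Convex Optimization over Submodular Polyhedra\\ and Gross Substitutes via Ordinary Network Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

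\begin{document}
\maketitle

\begin{abstract}
We study the exact minimization of an arbitrary convex function over the base polytope of a submodular function given by a value oracle. We show that it suffices to minimize the same function over $O(n^6\log^2 n)$ explicit network flow polytopes, where $n$ is the size of the ground set. The reduction is deterministic and strongly polynomial. Consequently, strongly polynomial algorithms for convex-cost network flows carry over to submodular flows as black boxes, an extension left open by the work of V\'egh (2016). The objective need not be separable, polyhedral, or quadratic. A second reduction replaces valuated matroids, and hence gross-substitutes valuations, by $O(n^4)$ networks with linear costs. It gives strongly polynomial algorithms that optimize the concave closures of such valuations over flows with quadratic costs, or over flows with gains and linear costs.
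\end{abstract}

\section{Introduction}

Many allocation problems combine an explicit network with constraints or preferences that are too large to list.
The feasible supplies of a producer may be described by a submodular function, and the preferences of a buyer by a gross-substitutes valuation.
Both are usually available only through a value oracle.
The network between producers and buyers has its own data, such as congestion costs and conversion rates.
When the explicit part can be optimized exactly in strongly polynomial time, does this remain true after the implicit part is added?

The basic model for this question is \emph{submodular flow} \citep{EG1977}.
For linear costs the answer is positive: the strongly polynomial algorithm for ordinary flows \citep{T1985} was followed by algorithms for submodular flows \citep{FT1987,FRZ1989}.
Ordinary flows have since moved well beyond linear costs.
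\citet{V2016} gives a strongly polynomial framework for separable convex costs, including all convex quadratic costs, and \citet{DKNOV2024} handle linear costs with gains.
These results leave the submodular versions open.
The algorithms for convex-cost submodular flow \citep{I1997,IMS2003} and for generalized independent flow \citep{EFT2004} are weakly polynomial.

A single reformulation cannot remove the implicit part, because some matroid polytopes have no extended formulation of polynomial size \citep{R2013}.
We show that a polynomial number of \emph{adaptively chosen} networks can remove it, whatever the convex objective is.

\subsection{Our Main Results}
Let $n$ be the size of the ground set.
We access the objective only through an exact solver for explicit network models (Definition~\ref{def:solver}).
Some such assumption is needed, since convex-cost flows can have irrational optima even without submodular constraints.
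We obtain three results.

\begin{enumerate}
\item \textbf{A reduction for base polytopes.}
A convex function can be minimized exactly over a base polytope with $O(n^6\log^2 n)$ solver calls and strongly polynomial additional work (Theorem~\ref{thm:main}).
The submodular function may take arbitrary real values.
The reduction also applies to monotone variational inequalities.

\item \textbf{A reduction for valuated matroids.}
Convex closures of valuated matroids can be eliminated with $O(n^4)$ solver calls and strongly polynomial additional work (Theorem~\ref{thm:val}).
The closures may appear in the constraints as well as in the objective.

\item \textbf{Transfer of strongly polynomial algorithms.}
For flow problems, both reductions only add capacitated arcs with linear costs.
Hence any strongly polynomial primal--dual algorithm that allows such arcs extends to submodular constraints and to gross-substitutes valuations (Corollary~\ref{cor:transfer}).
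\end{enumerate}

\paragraph{Our Techniques.}
The exchange capacities at a base $y$ define a network polytope inside the base polytope.
Optimizing over it gives a price vector, which either certifies optimality or separates $y$ from an optimal solution $x^*$.
Approaching $x^*$ geometrically is not enough, since $x^*$ can be arbitrarily close to a face without lying on it.
We maintain upper bounds on the exchange capacities of $x^*$ and sort them into layers by magnitude.
If the polytope looks like a cone at the scale of a layer, we fix the coordinates of that layer at zero and search only the others.
Each search finds an optimum or lowers an upper bound.
The main point is that every such decrease crosses one of polynomially many thresholds, which are determined by the at most $n(n-1)$ true exchange capacities of $x^*$.

\subsection{Other Related Work}
The approximation of a nonnegative submodular function by a directed cut function (Lemma~\ref{lem:cut}) is known; see \citet{DDSSS2013}.
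\citet{AKMSV2021} iterate such approximations to minimize decomposable submodular functions by maximum flows, in weakly polynomial time.
Keeping partial knowledge of an optimum in a digraph is standard in submodular function minimization \citep{IFF2001}, and layering variables by magnitude goes back to \citet{VY1996}.
We combine these ideas with the ellipsoid method and, for valuated matroids, with simultaneous Diophantine approximation \citep{LLL1982,GLS1988}.

\citet{FT1987} replace a linear objective by an equivalent one with short entries.
\citet{DVZ2022} solve linear programs in the oracle model in time that depends on a condition number of the constraint matrix.
Our bounds involve no condition number of the objective or of the side constraints.
For background on valuated matroids and gross substitutes, see \citet{DW1992}, \citet{FY2003}, and \citet{M2003}.

\section{Preliminaries}\label{sec:prelim}

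This section collects the tools that we use.
Omitted proofs are in Appendix~\ref{app:prelim}.

Let $V$ be a set of size $n\ge2$.
Let $A$ be the set of ordered pairs of distinct elements of $V$, called \emph{arcs}, and put $m=|A|=n(n-1)$.
We write $\chi_S$ for the characteristic vector of $S$, and $x(S)=\sum_{i\in S}x_i$.
For $a=(i,j)$ and $p\in\R^V$, put $\chi_a=\chi_{\{i\}}-\chi_{\{j\}}$ and $p_a=p_i-p_j$.
The \emph{boundary} of $\xi\in\R^A$ is $\partial\xi=\sum_a\xi_a\chi_a$.
Let $\delta(S)=\{(i,j):i\in S,\ j\notin S\}$ and $t^+=\max\{t,0\}$.

Arithmetic operations, comparisons, and oracle calls have unit cost.
An algorithm is \emph{strongly polynomial} if the number of these steps is polynomial in the dimension and, on rational data, all computed numbers have polynomial size.

\subsection{Base Polytopes and Exchange Capacities}
Let $f\colon2^V\to\R$ be submodular with $f(\emptyset)=0$.
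Its \emph{base polytope} is
\[
B(f)=\{x\in\R^V: x(S)\le f(S)\ (S\subseteq V),\ x(V)=f(V)\}.
\]
For any $x$ with $x(V)=f(V)$, define the \emph{slack} $s_x(S)=f(S)-x(S)$.
The greedy algorithm \citep{E1970} gives
\begin{equation}\label{eq:h}
h_x(p):=\max_{x'\in B(f)}\ip{p}{x'-x}=\int_{\R}s_x(\{i:p_i\ge\zeta\})\,d\zeta .
\end{equation}
For $x\in B(f)$, the \emph{exchange capacity} $c_x(a)=\min\{s_x(S):a\in\delta(S)\}$ is the largest $t$ with $x+t\chi_a\in B(f)$.

\begin{fact}[\citealp{E1970,IFF2001,S2003}]\label{fact:sfm}
A submodular function can be minimized in strongly polynomial time.
If $f'$ is also submodular with $f'(\emptyset)=0$ and $f'(V)=f(V)$, then one can find in strongly polynomial time either a point of $B(f)\cap B(f')$ or a set $S$ with $f(S)+f'(V\setminus S)<f(V)$.
\end{fact}

\begin{lemma}\label{lem:cut}
Let $\cF\subseteq2^V$ be closed under union and intersection, and let $s$ be nonnegative and submodular on $\cF$.
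Put $c(a)=\min\{s(T):T\in\cF,\ a\in\delta(T)\}$.
Then every $S\in\cF\setminus\{\emptyset,V\}$ satisfies
\[
\max_{a\in\delta(S)}c(a)\le s(S)\le\sum_{a\in\delta(S)}c(a).
\]
\end{lemma}

\subsection{Valuated Matroids}\label{sec:vm}
Let $\cB$ be the base family of a matroid.
A function $\omega\colon\cB\to\R$, taken to be $+\infty$ outside $\cB$, is a \emph{valuated matroid} if for all $X,Y\in\cB$ and $i\in X\setminus Y$ there is $j\in Y\setminus X$ with
\[
\omega(X)+\omega(Y)\ge\omega(X-i+j)+\omega(Y+i-j).
\]
It is given by a value oracle and one base.
Its \emph{convex closure} $\bar\omega(x)$ is the minimum expected value of $\omega$ over distributions on $\cB$ with marginals $x$.
The domain of $\bar\omega$ is the matroid base polytope.

\begin{fact}[\citealp{DW1992,M2003}]\label{fact:local}
For $\lambda\ge0$ and a vector $p$, a base minimizes $\lambda\omega(X)-p(X)$ over $\cB$ if and only if no single exchange improves it.
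The minimizers are the bases of a matroid.
\end{fact}

Let $v\colon2^E\to\R$ be a gross-substitutes valuation, and add a set $E'$ of $|E|$ dummy elements.
Then $\omega(X)=-v(X\cap E)$ is a valuated matroid on the $|E|$-element subsets of $E\cup E'$ \citep{FY2003,M2003}.
The concave closure of $v$ is $\bar v(x)=\max_{x'}\{-\bar\omega(x,x')\}$, where $x'$ ranges over the dummy coordinates.

\subsection{Localization with a Margin}
We use the ellipsoid method in the following form.

\begin{lemma}\label{lem:loc}
Let $d\ge1$, and let $\kappa\in(0,1/2]$ be the reciprocal of an integer.
There is a deterministic procedure $\textsc{Locate}(d,\kappa)$ that successively proposes $O(d^2\log(d/\kappa))$ rational points $z\in[0,1]^d$, receives a nonzero vector $g\in\R^d$ for each, and guarantees that no $\hat z\in[0,1]^d$ satisfies
\begin{equation}\label{eq:margin}
\ip{g}{\hat z-z}\ge\kappa\|g\|_1
\end{equation}
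for all the pairs $(z,g)$.
Its number of operations and the sizes of its proposals are polynomial in $d$ and $\log(1/\kappa)$.
\end{lemma}

\section{Our Model and Slack Structures}

We first specify how the objective is accessed.
We then describe the slacks of an unknown optimal base in terms of upper bounds on its exchange capacities.

\subsection{Our Model}
We wish to minimize a convex function $\varphi$ with values in $\R\cup\{+\infty\}$ over an implicitly given polyhedron $C$.
Side constraints are encoded in $\dom\varphi$.
The problem is \emph{feasible} if $C\cap\dom\varphi\ne\emptyset$, and we assume that the minimum is then attained.
A \emph{model} is a nonempty, explicitly given polyhedron $N\subseteq C$.

\begin{definition}\label{def:solver}
A \emph{solver call} on a model $N$ returns one of the following.
\begin{enumerate}[label=(\roman*)]
\item A point $x\in N\cap\dom\varphi$ and a vector $\pi$ such that $-\pi$ is a subgradient of $\varphi$ at $x$ and $x$ maximizes $\ip{\pi}{\cdot}$ over $N$.
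\item A vector $\pi$ with $\ip{\pi}{x'}>\sup_N\ip{\pi}{\cdot}$ for all $x'\in\dom\varphi$.
\end{enumerate}
\end{definition}

These are the usual certificates of optimality and infeasibility over $N$.
The next lemma is the only place where we use the convexity of $\varphi$.

\begin{lemma}\label{lem:solver}
Let $\pi$ be returned by a solver call on $N$.
Every optimal solution $x^*$ over $C$ satisfies $\ip{\pi}{x^*}\ge\sup_N\ip{\pi}{\cdot}$.
If $\sup_N\ip{\pi}{\cdot}=\sup_C\ip{\pi}{\cdot}$, then the answer is also correct for $C$: in case~{\rm(i)} the point $x$ is optimal, and in case~{\rm(ii)} the problem is infeasible.
\end{lemma}

\begin{proof}
Both claims are immediate in case~(ii).
In case~(i), we have $\varphi(x')\ge\varphi(x)-\ip{\pi}{x'-x}$ for all $x'$.
Taking $x'=x^*$ and using $\varphi(x^*)\le\varphi(x)$ proves the first claim.
If the suprema agree, then $\ip{\pi}{x'-x}\le0$ on $C$, which proves the second.
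\end{proof}

For $C=B(f)$ and $y\in B(f)$, we use the \emph{network model}
\[
N(y)=\{y+\partial\xi:0\le\xi_a\le c_y(a)/m\ (a\in A)\}.
\]
Each of its points is an average of $m$ points $y+m\xi_a\chi_a\in B(f)$, so $N(y)\subseteq B(f)$.
Put $H_y(p)=\sum_ac_y(a)\,p_a^+$.
The maximum of $\ip{p}{\cdot}$ over $N(y)$ is $\ip{p}{y}+H_y(p)/m$.
Integrating the upper bound of Lemma~\ref{lem:cut} over the level sets of $p$ gives $h_y(p)\le H_y(p)$.

Suppose that a solver call on $N(y)$ returns the vector $p$.
If $H_y(p)=0$, then $h_y(p)=0$, and the answer is correct for $B(f)$ by Lemma~\ref{lem:solver}.
In any case, every optimal solution $x^*$ satisfies
\begin{equation}\label{eq:call}
h_{x^*}(p)\le h_y(p)-H_y(p)/m\le H_y(p).
\end{equation}

\subsection{Layers and a Surrogate Optimum}\label{sec:layers}
Fix an optimal solution $x^*\in B(f)$, and write $s^*=s_{x^*}$ and $c^*=c_{x^*}$.
Suppose that we know a vector $u\in\R^A$ with $u\ge c^*$.
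Put $U(S)=\max_{a\in\delta(S)}u_a$.
Lemma~\ref{lem:cut} gives $s^*(S)\le mU(S)$ for $\emptyset\ne S\ne V$.
For $\mu\ge0$, let $G_\mu$ be the digraph on $V$ with arc set $\{a:u_a\ge\mu\}$.

\begin{lemma}\label{lem:order}
In strongly polynomial time, we can number the elements of $V$ as $1,\dots,n$ so that the following holds for each $k<n$.
With $S_k=\{1,\dots,k\}$, the elements $k$ and $k+1$ lie in one strong component of $G_{U(S_k)}$.
\end{lemma}

\begin{proof}
The digraph $G_0$ is complete, and its strong components are refined as $\mu$ increases.
Whenever a component splits, order its parts so that no remaining arc goes from an earlier part to a later one.
This yields a numbering in which, for every $\mu$, the components of $G_\mu$ are intervals and no arc of $G_\mu$ goes from an earlier component to a later one.
If $k$ and $k+1$ lay in different components for $\mu=U(S_k)$, then no arc of $G_\mu$ would leave $S_k$.
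This contradicts the definition of $U(S_k)$.
\end{proof}

Use this numbering, and put $K=\{1,\dots,n-1\}$.
Let $x^\circ\in B(f)$ be the greedy base, defined by $x^\circ(S_k)=f(S_k)$ for all $k\le n$, and write $s^\circ=s_{x^\circ}$.
For $t\in\R^K$, let
\[
x(t)=x^\circ-\sum_{k\in K}t_k\,\chi_{(k,k+1)}.
\]
Put $e_k(S)=\ip{\chi_S}{\chi_{(k,k+1)}}\in\{0,\pm1\}$ and $K(S)=\{k:e_k(S)\ne0\}$.
Then
\begin{equation}\label{eq:slack}
s_{x(t)}(S)=s^\circ(S)+\sum_{k\in K(S)}e_k(S)\,t_k .
\end{equation}
We have $x^*=x(t^*)$, where
\[
t^*_k:=s^*(S_k)\in[0,\tau_k],\qquad \tau_k:=mU(S_k).
\]

Set
\[
\varepsilon=\frac1{16m^2n^2},\qquad \Gamma=\frac{n^2}{\varepsilon}.
\]
Sort the indices $k$ with $\tau_k>0$ by $\tau_k$, and split the list wherever two consecutive values differ by a factor larger than $\Gamma$.
The resulting groups are the \emph{layers}.
For a layer $J$, let $\alpha_J$ and $\beta_J$ be the smallest and the largest value of $\tau$ on $J$.
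Then $\beta_J\le\Gamma^{n-2}\alpha_J$, and every index $l$ in a lower layer has $\tau_l<\alpha_J/\Gamma$.

Let $\cF_J$ be the family of sets $S$ such that $\tau_k\le\beta_J$ for all $k\in K(S)$.
These are the unions of the intervals obtained by cutting $V$ after every $k$ with $\tau_k>\beta_J$.
Define
\[
c_J(a)=\min\{s^\circ(S):S\in\cF_J,\ a\in\delta(S)\},\qquad
\nu_J=\max\{c_J(a):c_J(a)\le\Gamma\beta_J\},
\]
where $\min\emptyset=+\infty$.
The maximum exists because $c_J(k,k+1)=0$ for $k\in J$.
By Lemma~\ref{lem:cut},
\begin{equation}\label{eq:gap}
s^\circ(S)\le m\nu_J\quad\text{or}\quad s^\circ(S)>\Gamma\beta_J\qquad(S\in\cF_J).
\end{equation}

We call $J$ and its indices \emph{active} if $\nu_J\ge\alpha_J/\Gamma$, and \emph{flat} otherwise.
Define the \emph{search radii} by $r_k=0$ if $\tau_k=0$, by $r_k=\tau_k$ if $k$ is active, and by
\begin{equation}\label{eq:radius}
r_k=\frac1\varepsilon\Bigl(m\nu_J+\sum_{l\text{ active},\ \tau_l<\alpha_J}\tau_l\Bigr)
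\qquad\text{if $k$ lies in a flat layer $J$}.
\end{equation}
In the last case, $r_k\le(m+n)\alpha_J/(\varepsilon\Gamma)=\alpha_J$.
Hence $r_k\le\tau_k$ for all $k$.
Put $R(S)=\sum_{k\in K(S)}r_k$.
By Fact~\ref{fact:sfm}, the radii can be computed from $u$ in strongly polynomial time, without knowledge of $x^*$.

The algorithm does not search for $x^*$ itself.
It searches for the \emph{surrogate} $\hat x=x(\hat t\,)$, where $\hat t_k=t^*_k$ for active $k$ and $\hat t_k=0$ otherwise.
We can write $\hat t_k=r_k\hat z_k$ with $\hat z\in[0,1]^K$.
The next lemma shows that the surrogate is almost a base, and that its slacks are almost dominated by those of $x^*$.

\begin{lemma}\label{lem:surrogate}
For every $S\subseteq V$,
\[
-\varepsilon R(S)\le s_{\hat x}(S)\le\Bigl(1+\frac1{2m}\Bigr)s^*(S)+\varepsilon R(S).
\]
\end{lemma}

\begin{proof}
We use~\eqref{eq:slack} throughout.
If $\tau$ vanishes on $K(S)$, then $s_{\hat x}(S)=s^*(S)\ge0$.
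Otherwise, choose $k\in K(S)$ with the largest $\tau_k$, and let $J$ be its layer.
Then $S\in\cF_J$.

Suppose that $J$ is active.
On $K(S)$, the vectors $\hat t$ and $t^*$ differ only in lower layers.
Hence
\[
|s_{\hat x}(S)-s^*(S)|\le n\alpha_J/\Gamma\le\varepsilon\tau_k\le\varepsilon R(S).
\]

Suppose that $J$ is flat.
If $s^\circ(S)\le m\nu_J$, then~\eqref{eq:radius} gives $|s_{\hat x}(S)|\le\varepsilon r_k\le\varepsilon R(S)$.
Otherwise, $s^\circ(S)>\Gamma\beta_J$ by~\eqref{eq:gap}.
Then both $s_{\hat x}(S)$ and $s^*(S)$ are at least $(\Gamma-n)\beta_J\ge2mn\beta_J$, and they differ by at most $n\beta_J$.
In each case, both inequalities follow.
\end{proof}

We next relate the radii to the true exchange capacities.
Let $\Sigma$ be the set of positive values of $c^*$.
It has at most $m$ elements and does not depend on $u$.

\begin{lemma}\label{lem:scale}
If $r_k>0$, then some $\sigma\in\Sigma$ satisfies $\Gamma^{-(n+1)}r_k\le\sigma\le\Gamma^{n}\tau_k$.
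\end{lemma}

\begin{proof}
First consider any layer $J$ with $\nu_J>0$, and take $S\in\cF_J$ with $s^\circ(S)=\nu_J$.
By~\eqref{eq:slack},
\[
\nu_J=s^*(S)-\sum_{l\in K(S)}e_l(S)\,s^*(S_l).
\]
The right-hand side involves at most $n$ slacks, each at most $\nu_J+n\beta_J\le2\Gamma\beta_J$.
One of them, say $s^*(T)$, is at least $\nu_J/n$.
By Lemma~\ref{lem:cut}, the number $\sigma_J=\max_{a\in\delta(T)}c^*(a)$ belongs to $\Sigma$ and satisfies
\begin{equation}\label{eq:sigma}
\frac{\nu_J}{nm}\le\sigma_J\le2\Gamma\beta_J\le\Gamma^n\alpha_J .
\end{equation}
If $J$ is active, then $\nu_J\ge\alpha_J/\Gamma\ge\beta_J/\Gamma^{n-1}$ and $nm\le\Gamma$ also give
\begin{equation}\label{eq:sigma-active}
\beta_J\le\Gamma^n\sigma_J .
\end{equation}

Now let $J$ be the layer of $k$.
If $J$ is active, take $\sigma=\sigma_J$.
If $J$ is flat, then $\varepsilon r_k$ is a sum of at most $n$ terms in~\eqref{eq:radius}.
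If the largest term is $m\nu_J$, then $\nu_J>0$ and $r_k\le n^2m^2\sigma_J/\varepsilon\le\Gamma^2\sigma_J$, so we again take $\sigma=\sigma_J$.
Otherwise, the largest term is $\tau_l$ for some $l$ in a lower active layer $J'$.
Then $r_k\le\Gamma\tau_l\le\Gamma^{n+1}\sigma_{J'}$ by~\eqref{eq:sigma-active}, and $\sigma_{J'}\le\Gamma^n\tau_k$ by~\eqref{eq:sigma}.
We take $\sigma=\sigma_{J'}$.
\end{proof}

\section{Our Algorithms}\label{sec:alg}

This section gives the two reductions.
The proof of one auxiliary lemma is deferred to Appendix~\ref{app:alg}.

\subsection{Overview}
The following example shows why some coordinates should be fixed at zero even when they are positive at the optimum.

\begin{example}
Let $n=3$ and $f(S)=1$ for $S\ne\emptyset$, so that $B(f)$ is the standard simplex and $c_y(i,j)=y_j$.
Suppose that the unique optimum is $x^*=(\frac{1-\gamma}2,\frac{1-\gamma}2,\gamma)$ for a tiny $\gamma>0$.
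Every $x\in N(y)$ has $x_3\ge2y_3/3$.
Starting at the barycenter and repeatedly moving to the optimum of the current model therefore takes $\Omega(\log(1/\gamma))$ calls.
In contrast, the single model $N(\frac12,\frac12,0)$ contains $x^*$ for every $\gamma\le1/6$.
\end{example}

\begin{algorithm}[t]
\caption{\textsc{Layered Search over Network Models}}\label{alg}
\begin{algorithmic}[1]
\STATE Set $u_{(i,j)}\leftarrow f(\{i\})+f(V\setminus\{i\})-f(V)$ for all $(i,j)\in A$.
\LOOP
\STATE Start a new phase. Compute from $u$ the numbering, $x^\circ$, and $r$ of Section~\ref{sec:layers}.
\FOR{each proposal $z$ of $\textsc{Locate}(n-1,\varepsilon)$}
\STATE Set $x^z\leftarrow x\bigl((r_kz_k)_{k\in K}\bigr)$.
\IF{some $S$ has $s_{x^z}(S)<-2\varepsilon R(S)$}
\STATE Answer the proposal with $g=(r_ke_k(S))_{k\in K}$.\label{line:cut1}
\ELSE
\STATE Find $y=x(t)\in B(f)$ with $|t_k-r_kz_k|\le2\varepsilon r_k$ for all $k$.\label{line:y}
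\STATE Call the solver on $N(y)$, and let $p$ be the returned vector.
\STATE Set $g_k\leftarrow r_k(p_{k+1}-p_k)$ for $k\in K$.
\IF{$H_y(p)=0$}
\STATE \textbf{return} the answer of the solver.\label{line:return}
\ELSIF{$H_y(p)\ge8m\varepsilon\|g\|_1$}
\STATE Answer the proposal with $g$.\label{line:cut2}
\ELSE
\STATE Choose $k$ and $S$ as in Lemma~\ref{lem:update}.
\STATE Set $u_a\leftarrow\min\{u_a,r_k/(2m)\}$ for all $a\in\delta(S)$, and end the phase.\label{line:update}
\ENDIF
\ENDIF
\ENDFOR
\ENDLOOP
\end{algorithmic}
\end{algorithm}

Algorithm~\ref{alg} works in phases.
Each phase searches for the current surrogate until it solves the problem or improves $u$.
Put
\[
L=\lceil(n+1)\log_2\Gamma\rceil=O(n\log n).
\]
In addition to the displayed steps, the algorithm stops and reports infeasibility in three situations: a proposal would be answered with $g=0$, \textsc{Locate} finishes, or Line~\ref{line:update} is executed more than $nm(2L+1)$ times.

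\begin{theorem}\label{thm:main}
Let $f$ be a submodular function on $n$ elements, given by a value oracle, and let $\varphi$ be convex.
Algorithm~\ref{alg} returns a minimizer of $\varphi$ over $B(f)$ or correctly reports infeasibility.
It makes $O(n^6\log^2n)$ solver calls on network models, and all its other work is strongly polynomial.
\end{theorem}

\subsection{Analysis of One Phase}
We first check that Line~\ref{line:y} can be carried out.
The points $x(t)$ with $|t_k-r_kz_k|\le2\varepsilon r_k$ form a translated sum of segments in the directions $\chi_{(k,k+1)}$.
This sum is the base polytope of the submodular function $f'(S)=x^z(S)+2\varepsilon R(S)$.
Since
\[
f(S)+f'(V\setminus S)-f(V)=s_{x^z}(S)+2\varepsilon R(S),
\]
Fact~\ref{fact:sfm} provides either the set $S$ of Line~\ref{line:cut1} or the base $y$ of Line~\ref{line:y}.

In the next two lemmas, we assume that $x^*$ exists and that $u\ge c^*$.

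\begin{lemma}\label{lem:valid}
Every vector $g$ used in Line~\ref{line:cut1} or Line~\ref{line:cut2} is nonzero and satisfies $\ip{g}{\hat z-z}\ge\varepsilon\|g\|_1$.
\end{lemma}

\begin{proof}
In Line~\ref{line:cut1}, we have $\|g\|_1=R(S)$.
Equation~\eqref{eq:slack} and Lemma~\ref{lem:surrogate} give
\[
\ip{g}{\hat z-z}=s_{\hat x}(S)-s_{x^z}(S)>\varepsilon\|g\|_1 .
\]
The strict inequality also shows that $g\ne0$.

In Line~\ref{line:cut2}, write $H=H_y(p)>0$.
The integral of $R$ over the level sets of $p$ equals $\sum_kr_k|p_{k+1}-p_k|=\|g\|_1$.
Integrating the upper bound of Lemma~\ref{lem:surrogate} and applying~\eqref{eq:call}, we obtain
\[
h_{\hat x}(p)\le\Bigl(1+\frac1{2m}\Bigr)h_{x^*}(p)+\varepsilon\|g\|_1
\le h_y(p)-\frac H{2m}+\varepsilon\|g\|_1 .
\]
By~\eqref{eq:h}, this means $\ip{p}{\hat x-y}\ge H/(2m)-\varepsilon\|g\|_1$.
The choice of $y$ gives $|\ip{p}{y-x^z}|\le2\varepsilon\|g\|_1$.
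Hence
\[
\ip{g}{\hat z-z}=\ip{p}{\hat x-x^z}\ge\frac H{2m}-3\varepsilon\|g\|_1 .
\]
Since $H>0$, this excludes $g=0$.
Since $H\ge8m\varepsilon\|g\|_1$, the right-hand side is at least $\varepsilon\|g\|_1$.
\end{proof}

If the price vector does not give a cut with enough margin, then one of its level sets is almost tight at $x^*$.

\begin{lemma}\label{lem:update}
Suppose that $H_y(p)<8m\varepsilon\|g\|_1$.
From $p$ and $r$, we can compute a set $S$ and an index $k\in K(S)$ with $r_k>0$ and $s^*(S)\le r_k/(2m)$.
\end{lemma}

\begin{proof}
Choose $k$ with the largest $|g_k|$, and put $\Delta=|p_{k+1}-p_k|$.
Then $0<\|g\|_1\le nr_k\Delta$.
Between $p_k$ and $p_{k+1}$ there is an open interval of length at least $\Delta/n$ that contains no entry of $p$.
Let $S=\{i:p_i\ge\zeta\}$ for $\zeta$ in this interval.
Then $k\in K(S)$.
By~\eqref{eq:h} and~\eqref{eq:call},
\[
s^*(S)\,\Delta/n\le h_{x^*}(p)\le H_y(p)<8mn\varepsilon r_k\Delta .
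\]
Thus $s^*(S)<8mn^2\varepsilon r_k=r_k/(2m)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
An answer returned in Line~\ref{line:return} is correct by Lemma~\ref{lem:solver}.
Suppose that the problem is feasible.
We show that none of the three additional stopping rules applies.

Initially $u\ge c^*$, because $c^*(i,j)\le s^*(\{i\})$ and $x^*_i\ge f(V)-f(V\setminus\{i\})$.
Lemma~\ref{lem:update} shows that Line~\ref{line:update} preserves this inequality.
By Lemma~\ref{lem:valid}, no proposal is answered with zero, and the point $\hat z$ of a phase satisfies~\eqref{eq:margin} for all proposals of that phase.
By Lemma~\ref{lem:loc}, \textsc{Locate} therefore never finishes.

It remains to count the updates.
Define the set of \emph{thresholds}
\[
\Theta=\{2^j\sigma/m:\sigma\in\Sigma,\ j\in\Z,\ |j|\le L\}.
\]
It is fixed throughout the run and has at most $m(2L+1)$ elements.
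Consider an update with index $k$ and set $S$.
We claim that some $\mu\in\Theta$ satisfies
\begin{equation}\label{eq:cross}
\frac{r_k}{2m}<\mu\le\frac{\tau_k}m=U(S_k).
\end{equation}
Take $\sigma$ from Lemma~\ref{lem:scale}.
If $\sigma>\tau_k$, halve it until it is at most $\tau_k$.
If $\sigma\le r_k/2$, double it until it exceeds $r_k/2$.
At most $L$ steps are needed, and the result lies in $(r_k/2,\tau_k]$ because $r_k\le\tau_k$.
Dividing by $m$ proves the claim.

Before the update, $k$ and $k+1$ lie in one strong component of $G_\mu$, by Lemma~\ref{lem:order} and~\eqref{eq:cross}.
After the update, no arc of $G_\mu$ leaves $S$, and $S$ contains exactly one of these two elements.
So the number of strong components of $G_\mu$ increases.
Since $u$ only decreases, this happens at most $n-1$ times for each $\mu$.
There are thus fewer than $nm(2L+1)$ updates, and the algorithm is correct.

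On every input, the stopping rules allow $O(n^4\log n)$ phases, each with $O(n^2\log n)$ proposals.
A proposal needs at most one solver call and polynomially many applications of Fact~\ref{fact:sfm}.

Finally, suppose that the data are rational.
The vectors $p$ affect later steps only through comparisons and through the answers to \textsc{Locate}, whose proposals have polynomial size.
A new value $r_k/(2m)$ is either half of an old entry of $u$, or an integer combination of $O(n)$ old entries and values of $f$ with polynomially bounded coefficients.
After $T$ phases, each entry of $2^Tu$ is therefore an integer combination of polynomially many values of $f$, with coefficients of $O((T+1)\log n)$ bits.
Hence $u$, $r$, and all the models have polynomial size.
\end{proof}

\begin{remark}
Let $F$ be a monotone set-valued operator, and suppose that some $x^*\in B(f)$ maximizes $\ip{\pi^*}{\cdot}$ over $B(f)$ with $-\pi^*\in F(x^*)$.
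Replace the subdifferential and the domain of $\varphi$ in Definition~\ref{def:solver} by $F$ and its domain.
In case~(i), monotonicity gives $\ip{\pi}{x^*-x}\ge\ip{\pi^*}{x^*-x}\ge0$.
So Lemma~\ref{lem:solver} still holds, and Algorithm~\ref{alg} solves the variational inequality within the same bounds.
\end{remark}

\subsection{Eliminating Valuated Matroids}
Let $\omega_1,\dots,\omega_\ell$ be valuated matroids whose ground sets $V_1,\dots,V_\ell$ partition $V$.
We now minimize a convex function $\varphi(x,\theta)$ over
\[
C=\{(x,\theta)\in\R^V\times\R^\ell:\theta_b\ge\bar\omega_b(x|_{V_b})\ \ (b=1,\dots,\ell)\}.
\]
The models are \emph{networks with linear costs}, of the form
\begin{equation}\label{eq:costmodel}
N=\Bigl\{(y+\partial\xi,\theta):\xi\in[0,\rho]^{A_1\cup\dots\cup A_\ell},\ \
\theta_b\ge\theta^\circ_b+\sum_{a\in A_b}w_a\xi_a\ \ (b=1,\dots,\ell)\Bigr\},
\end{equation}
where $A_b$ is a set of arcs inside $V_b$.

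\begin{theorem}\label{thm:val}
We can find a minimizer of $\varphi$ over $C$, or detect infeasibility, with $O(n^4)$ solver calls on models of the form~\eqref{eq:costmodel} and strongly polynomial additional work.
\end{theorem}

For a valuated matroid $\omega$ and a positive integer $D$, a \emph{$D$-decomposition} of $y$ is a multiset of $D$ bases with average $y$, all of which minimize $\omega(X)-p(X)$ for a common vector $p$.
The average of $\omega$ over its members is then $\bar\omega(y)$.
Its \emph{exchange graph} has an arc $a=(i,j)$ if some member $X$ has $i\notin X$, $j\in X$, and $X+i-j\in\cB$.
The length $w_a$ is the least value of $\omega(X+i-j)-\omega(X)$ over such members.
By Fact~\ref{fact:local}, for $\lambda\ge0$,
\begin{equation}\label{eq:potential}
\text{all members minimize }\lambda\omega(X)-q(X)\iff q_a\le\lambda w_a\text{ for every arc }a.
\end{equation}
In particular, the exchange graph has no negative cycle.

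\begin{lemma}\label{lem:decomp}
Let $y\in\dom\bar\omega$ with $Dy$ integral.
A $D$-decomposition of $y$, stored with multiplicities, can be computed with a number of operations and value queries polynomial in $n$ and $\log D$.
\end{lemma}

\begin{lemma}\label{lem:deep}
Let $y\in\R^V$ with $Dy$ integral.
With at most one solver call, we can either solve the problem or find $g\ne0$ such that every optimal solution $(x^*,\theta^*)$ satisfies
\[
\ip{g}{x^*-y}\ge\frac{\|g\|_\infty}{mD}.
\]
The number of other operations is polynomial in $n$ and $\log D$.
\end{lemma}

\begin{proof}
Use Fact~\ref{fact:sfm} to test whether each $y|_{V_b}$ lies in its matroid base polytope.
The defining inequalities have coefficients in $\{0,\pm1\}$ and integral right-hand sides.
A violated one is thus violated by at least $1/D$, and it gives the required $g$.

Otherwise, compute a $D$-decomposition of each $y|_{V_b}$.
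Let $A_b$ and $w$ be the arcs and lengths of its exchange graph, and put $\theta^\circ_b=\bar\omega_b(y|_{V_b})$ and $\rho=1/(mD)$.
Performing one exchange in one member shows that $\bar\omega_b(y|_{V_b}+\chi_a/D)\le\theta^\circ_b+w_a/D$ for $a\in A_b$.
By convexity, the set $N$ in~\eqref{eq:costmodel} is contained in $C$.

Call the solver on $N$, and write $\pi=(p,-\lambda)$.
We have $\lambda\ge0$, since $\ip{\pi}{\cdot}$ is bounded above on $N$.
Put $w'_a=\lambda_bw_a$ for $a\in A_b$, and $H=\sum_a(p_a-w'_a)^+$.
Then
\begin{equation}\label{eq:supN}
\sup_N\ip{\pi}{\cdot}=\ip{p}{y}-\ip{\lambda}{\theta^\circ}+\rho H .
\end{equation}
Let $q_i$ be the minimum of $p_j+w'(P)$ over all $j$ and all paths $P$ from $i$ to $j$ in the exchange graphs, including the empty path.
There is no negative cycle, so $q_a\le w'_a$ for all arcs.
Summing along a simple minimizing path gives $0\le p_i-q_i\le H$.
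By~\eqref{eq:potential},
\begin{equation}\label{eq:supC}
\ip{q}{x-y}\le\ip{\lambda}{\theta-\theta^\circ}\qquad((x,\theta)\in C).
\end{equation}

If $H=0$, then $q=p$.
By~\eqref{eq:supN} and~\eqref{eq:supC}, the suprema over $N$ and $C$ agree, and Lemma~\ref{lem:solver} solves the problem.
If $H>0$, then $g=p-q$ is nonzero.
Using~\eqref{eq:supC}, Lemma~\ref{lem:solver}, and~\eqref{eq:supN}, we obtain
\[
\ip{g}{x^*-y}\ge\ip{p}{x^*-y}-\ip{\lambda}{\theta^*-\theta^\circ}\ge\rho H\ge\rho\|g\|_\infty .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:val}]
Put $D_0=2^{n^2}(2nm)^n$ and $\kappa=1/(2nmD_0)$, and run $\textsc{Locate}(n,\kappa)$.
For a proposal $z$, simultaneous Diophantine approximation \citep{LLL1982} finds in polynomial time an integer $1\le D\le D_0$ and a vector $y$ with $Dy$ integral and $\|y-z\|_\infty\le1/(2nmD)$.
Apply Lemma~\ref{lem:deep} to $y$.
Unless this solves the problem, answer the proposal with the resulting $g$.
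Every optimal solution satisfies
\[
\ip{g}{x^*-z}\ge\frac{\|g\|_1}{nmD}-\frac{\|g\|_1}{2nmD}\ge\kappa\|g\|_1 .
\]
Since $x^*\in[0,1]^V$, \textsc{Locate} can finish only if the problem is infeasible.
It makes $O(n^2\log(n/\kappa))=O(n^4)$ proposals.
The sizes of $z$, $y$, and $D$ are polynomial in $n$, and each model is built from these numbers and polynomially many oracle values.
Hence the additional work is strongly polynomial.
\end{proof}

\section{Applications to Flows and Markets}

Consider the problem
\begin{equation}\label{eq:P}
\text{minimize}\quad\sum_{e}F_e(\eta_e)+\psi(x)
\qquad\text{subject to}\quad M\eta=d+x,\quad\underline\eta\le\eta\le\overline\eta .
\end{equation}
Here the bounds are finite, and each $F_e$ is a real-valued convex function.
The rows of the matrix $M$ include $V$, and $x\in\R^V$ is extended by zeros to the other rows.
The function $\psi$ is either the indicator function of $B(f)$ or a sum of convex closures of valuated matroids on disjoint ground sets.
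We call the problem \emph{explicit} if $x$ and $\psi$ are absent.
A \emph{linear arc} is a bounded variable with a linear cost whose column is $-\chi_a$ for some $a\in A$.

\subsection{Transfer of Strongly Polynomial Algorithms}

\begin{corollary}\label{cor:transfer}
Take a class of explicit problems that is closed under changing $d$ and adding linear arcs.
Suppose that a strongly polynomial algorithm returns, for each problem in the class, an optimal solution with Lagrange multipliers for the equations, or a Farkas certificate of infeasibility.
Then~\eqref{eq:P} is solvable in strongly polynomial time whenever its explicit part belongs to the class.
\end{corollary}

\begin{proof}
Let $\varphi_0(x)$ be the minimum of $\sum_eF_e(\eta_e)$ under the constraints of~\eqref{eq:P}.
This function is convex and lower semicontinuous, with a compact domain.
Apply Theorem~\ref{thm:main} to $\varphi_0(x)$, or Theorem~\ref{thm:val} to $\varphi_0(x)+\sum_b\theta_b$.
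Substituting $x=y+\partial\xi$ turns minimization over a model into an explicit problem with at most $m$ additional linear arcs.
Their costs $w$ are zero in the first case.

Let $p$ be optimal multipliers for the equations $M\eta-\partial\xi=d+y$.
Then $\eta$ minimizes $\sum_eF_e(\eta_e)+\ip{p}{M\eta}$ within its bounds, so $-p|_V$ is a subgradient of $\varphi_0$ at $x$.
Also, $\xi$ maximizes $\sum_a(p_a-w_a)\xi_a$ within its bounds.
This is an answer of type~(i), with $\pi=p|_V$ or $\pi=(p|_V,-\mathbf 1)$.
A Farkas certificate is a vector $p$ with $\ip{p}{M\eta-d}>\ip{p}{y+\partial\xi}$ for all $\eta$ and $\xi$ within their bounds.
It gives an answer of type~(ii), with $\pi=p|_V$ or $\pi=(p|_V,\mathbf 0)$.
\end{proof}

When $M$ is the incidence matrix of a digraph and $\psi$ is the indicator of $B(f)$, problem~\eqref{eq:P} is the separable convex submodular flow problem.
Thus, for every class of costs that contains the linear ones, a strongly polynomial primal--dual algorithm for ordinary flows yields a strongly polynomial algorithm for submodular flows.
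Two published theorems supply such algorithms.

\begin{fact}\label{fact:explicit}
Primal and dual optimal solutions can be computed in strongly polynomial time for
{\rm(a)} minimum-cost flows with separable convex quadratic costs \citep{V2016}, and
{\rm(b)} linear programs with bounded variables whose equality constraints have at most two nonzero entries per column \citep{DKNOV2024}.
\end{fact}

In~(a), multipliers are shortest-path potentials for the marginal costs.
In both cases, Farkas certificates come from the dual of the usual phase-one program, which is of type~(b).
Both classes therefore satisfy the hypothesis of Corollary~\ref{cor:transfer}.

\subsection{Markets with Gross Substitutes}
Suppose that divisible goods are shipped through a capacitated network.
Each buyer $b$ receives a vector $x_b\in[0,1]^{E_b}$ at a private set $E_b$ of terminals.
She values it at $\bar v_b(x_b)$, the concave closure of a gross-substitutes valuation $v_b$ given by a value oracle.
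Welfare is total value minus shipping cost.

\begin{corollary}
A welfare-maximizing shipment can be computed in strongly polynomial time if the shipping costs are separable convex quadratic.
The same holds if the costs are linear and each arc has an arbitrary positive conversion rate.
\end{corollary}

\begin{proof}
Represent each $v_b$ by a valuated matroid as in Section~\ref{sec:vm}.
Feed each dummy element by a free arc of capacity one from a new source.
Give this source a supply equal to the number of dummy elements, and let it discharge the unused part through a free arc to a new sink.
In the case with conversion rates, the sink absorbs this part through a column with one nonzero entry.
In the case without them, the total amount delivered to the buyers is fixed by the given supplies.
Hence so is the total amount that the dummy elements receive, and we give the sink the corresponding demand.
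Now apply Corollary~\ref{cor:transfer} with Fact~\ref{fact:explicit}.
\end{proof}

Theorem~\ref{thm:val} also allows linear constraints on the values themselves.
An example is the max--min fair fractional allocation problem \citep{KS2020}:
\[
\text{maximize}\quad t\qquad\text{subject to}\quad\bar v_b(x_b)\ge t\ \text{ for all }b,\qquad\sum_bx_b\le\mathbf 1 .
\]
For this problem, and more generally for any linear objective that is bounded under explicit linear side constraints, each solver call is an explicit linear program.
Any strongly polynomial algorithm for linear programming, such as the one announced in a recent preprint \citep{LP2026}, therefore makes these problems strongly polynomial.
None of our other results depends on that preprint.

\section{Concluding Remarks}
We showed that a submodular constraint or a family of gross-substitutes valuations can be replaced by polynomially many explicit networks, for any convex objective.
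The number of networks depends only on the size of the ground set.
Exact algorithms for convex-cost flows and for flows with gains therefore extend to these implicit structures without any change to their internals.

Our exponents are large, and both reductions use the ellipsoid method.
It would be useful to find a combinatorial search with fewer solver calls.
The proofs also rely on the fact that the polytopes involved have only $O(n^2)$ edge directions.
We do not know whether a similar reduction exists for arbitrary $0/1$ polytopes given by an optimization oracle.

\appendix

\section{Omitted Proofs in Section~\ref{sec:prelim}}\label{app:prelim}

\subsection{Proof of Lemma~\ref{lem:cut}}
\begin{proof}
The lower bound holds by the definition of $c$.
For $(i,j)\in\delta(S)$, let $T_{ij}\in\cF$ attain $c(i,j)$.
Then $S=\bigcup_{i\in S}\bigcap_{j\notin S}T_{ij}$.
Submodularity and nonnegativity imply that both $s(T\cup T')$ and $s(T\cap T')$ are at most $s(T)+s(T')$.
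Applying this repeatedly proves the upper bound.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:loc}}
\begin{proof}
We use the central-cut ellipsoid method \citep[Theorem~3.2.1]{GLS1988}, or bisection if $d=1$.
Started from a ball of radius $d$ around the origin, it reaches volume less than $(\kappa/4)^d$ in $O(d^2\log(d/\kappa))$ iterations.
Its centers are rational and have polynomial size.
Its final ellipsoid contains every point of the ball that satisfies all the cuts.

If a center lies outside $[0,1]^d$, we cut with a violated bound.
Otherwise, we propose the center $z$ and scale the answer so that $\|g\|_1=1$.
By binary search, we find a vector $\tilde g$ with $O(\log(d/\kappa))$ bits per entry and $\|\tilde g-g\|_1\le\kappa/4$.
We keep the halfspace $\{z':\ip{\tilde g}{z'-z}\ge0\}$.

Suppose that $\hat z\in[0,1]^d$ satisfies~\eqref{eq:margin} for all proposals.
Let $Q$ be the set of $z'\in[0,1]^d$ with $\|z'-\hat z\|_\infty\le\kappa/4$.
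For $z'\in Q$,
\[
\ip{\tilde g}{z'-z}\ge\ip{g}{z'-z}-\kappa/4\ge\kappa/2 .
\]
So $Q$ satisfies all the cuts.
Its volume is at least $(\kappa/4)^d$, a contradiction.
\end{proof}

\section{Omitted Proof in Section~\ref{sec:alg}}\label{app:alg}

\begin{proof}[Proof of Lemma~\ref{lem:decomp}]
We combine scaling with the shortest-path step of valuated matroid intersection \citep{M2003}.
Let $P=\dom\bar\omega$.

\emph{A unit step.}
Suppose that we have a $D$-decomposition whose members sum to $d$, and let $d'\ne d$ be an integer point of $DP$.
Choose $i$ with $d'_i>d_i$, and let $S$ be the set of elements reachable from $i$ in the exchange graph.
No arc leaves $S$.
By~\eqref{eq:potential} with $\lambda=0$ and $q=\chi_S$, every member maximizes $|X\cap S|$.
Hence $d(S)\ge d'(S)$, and some $j\in S$ has $d'_j<d_j$.

By shortest-path duality, we can compute $p$ with $p_a\le w_a$ on all arcs and with equality along some path from $i$ to $j$.
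Let $\mathcal M$ be the matroid of minimizers of $\omega(X)-p(X)$.
All members are bases of $\mathcal M$.
The arcs with $p_a=w_a$ are exactly the exchanges that turn some member into another base of $\mathcal M$.
Among the paths from $i$ to $j$ that consist of such arcs, take one with the fewest arcs.
Assign each of its arcs to a member in which it is such an exchange, and perform all the exchanges.

The path has no shortcut.
So the exchanges assigned to one member form the unique perfect matching between its entering and leaving elements in its exchangeability graph for $\mathcal M$.
By the unique matching theorem \citep[Theorem~39.13]{S2003}, the member remains a base of $\mathcal M$.
We obtain a $D$-decomposition with sum $d+\chi_{(i,j)}$.
The step reduces $\|d-d'\|_1$ by two and creates at most $n$ new distinct bases.

\emph{Scaling.}
Put $D^{(l)}=\lfloor D/2^l\rfloor$ for $0\le l\le\lfloor\log_2D\rfloor$.
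Choose an integer point $d^{(l)}\in D^{(l)}P$ between $\lfloor D^{(l)}y\rfloor$ and $\lceil D^{(l)}y\rceil$.
It exists and can be found by submodular function minimization, since a nonempty intersection of an integral base polytope with an integral box is again an integral base polytope \citep{M2003}.
Note that $d^{(0)}=Dy$.

For the largest $l$, we have $D^{(l)}=1$, and $d^{(l)}$ is a single base.
This is a $1$-decomposition, as we may take $p$ to be large on that base.
To pass from $l$ to $l-1$, double all multiplicities, and add one more copy of a member if $D^{(l-1)}$ is odd.
The result is a $D^{(l-1)}$-decomposition whose sum differs from $d^{(l-1)}$ by less than four in each coordinate.
At most $2n$ unit steps bring it to $d^{(l-1)}$.
In total there are $O(n\log(2D))$ unit steps and $O(n^2\log(2D))$ distinct bases, which proves the bound.
\end{proof}

\end{document}
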